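\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\LCS}{\mathrm{LCS}}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\LT}{\mathrm{LT}}

\title{Synchronization Strings: Tight Alphabet Size,\\ Highly Explicit Constructions, and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the number of symbols needed for an \textbf{$\eps$-synchronization string}, and we attain it with a highly explicit construction:
\begin{itemize}
\item We construct an \textbf{infinite $\eps$-synchronization string over $O(\eps^{-3/2})$ symbols}. This matches the lower bound of Cheng, Haeupler, Li, Shahrasbi, and Wu. The best previous bounds were $O(\eps^{-2})$ for existence and $O(\eps^{-3})$ for highly explicit constructions.
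\item The construction is deterministic and elementary. For fixed $\eps$, the $i^{th}$ symbol costs \textbf{$O(\log\log i)$ arithmetic operations} and the first $n$ symbols cost $O(n)$.
\item The same alphabet size suffices for an \textbf{infinite long-distance} synchronization string whose $i^{th}$ symbol is computable in $O(\log i)$ time.
\end{itemize}
The method also settles two questions in combinatorics on words:
\begin{itemize}
\item The longest \textbf{twins} guaranteed in a word of length $n\ge 6k$ over $k$ letters have length $\Theta(k^{-2/3}n)$.
\item Two i.i.d.\ random permutations of $n$ letters can have an expected longest common subsequence of length $O(n^{1/3})$. This \textbf{disproves a conjecture of Bukh and Zhou}.
\end{itemize}
\end{abstract}

\section{Introduction}

This paper shows that the smallest alphabet supporting arbitrarily long $\eps$-synchronization strings has size $\Theta(\eps^{-3/2})$.

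\medskip

In an $\eps$-synchronization string, two neighboring intervals of total length $l$ always have edit distance greater than $(1-\eps)l$. Haeupler and Shahrasbi~\cite{HS17} introduced these strings as a substitute for sequence numbers. If a stream of data is labeled with such a string, then a receiver can recover the positions of most of the symbols that survive insertions and deletions, although the labels come from an alphabet of constant size. This idea underlies insertion-deletion codes approaching the Singleton bound, channel simulations, and interactive coding schemes. See~\cite{HS21} for a survey.

\medskip

Two costs come with the labels. They take up space in every transmitted symbol, and they have to be computed. In~\cite{HS18} the second cost was made very small: there is an infinite $\eps$-synchronization string over $\eps^{-O(1)}$ symbols whose $i^{th}$ symbol is computable in $O(\log i)$ time. Such a construction is called \emph{highly explicit}. The first cost was not known even for non-explicit strings. Cheng, Haeupler, Li, Shahrasbi, and Wu~\cite{CHLSW} placed it between $\Omega(\eps^{-3/2})$ and $O(\eps^{-2})$.

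\medskip

The exponent $2$ is what random strings give, since two random strings over $k$ symbols have a common subsequence covering about a $k^{-1/2}$ fraction of their length. We give an algebraic construction in which this fraction is $O(k^{-2/3})$ for neighboring intervals at every scale. It closes the gap in favor of the lower bound, and it is highly explicit.

\section{Results, Structure of the Paper, and Related Work}

We state each result together with the earlier work it should be compared to.

\subsection{Highly Explicit Infinite Synchronization Strings over $O(\eps^{-3/2})$ Symbols}

The existence proof of~\cite{HS17} needs $O(\eps^{-4})$ symbols, and the highly explicit construction of~\cite[Theorem 2.1]{HS18} needs an unspecified polynomial in $1/\eps$. These bounds were lowered in~\cite{CHLSW} to $O(\eps^{-2})$ for polynomial time constructions and $O(\eps^{-3})$ for highly explicit ones. To our knowledge they have not been improved since. Recent work of Xu, Fu, Qiao, and Tao~\cite{XFQT} settles the opposite regime by showing that three symbols suffice for some $\eps$ close to $1$.

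Section~\ref{sec:main} proves our main theorem. Its implied constants are absolute.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is an infinite $\eps$-synchronization string $S$ over an alphabet of size $O(\eps^{-3/2})$. After $O(1/\eps)$ preprocessing time, a deterministic algorithm computes any substring $S[i,i+m)$ with
\[
O\big(m+\log\log(1/\eps)\cdot\log\log(i+m)\big)
\]
arithmetic operations on integers of $O(\log\frac{i+m}{\eps})$ bits.
\end{theorem}

For fixed $\eps$, the $\log i$ symbols starting at position $i$ thus take $O(\log i)$ time, as in~\cite{HS18}, and a single symbol takes $O(\log\log i)$ operations. The proof uses neither the Lov\'asz local lemma nor expander codes. Together with the known lower bound, whose short proof we recall in Appendix~\ref{app:lower}, it gives the order of the alphabet size for all parameters.

\begin{theorem}\label{thm:tight}
For all $n\ge1$ and $0<\eps<1$, the smallest alphabet over which an $\eps$-synchronization string of length $n$ exists has size $\Theta(\min\{n,\eps^{-3/2}\})$.
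\end{theorem}

The constant in our upper bound is very large, and we make no attempt to optimize it.

\subsection{Infinite Long-Distance Synchronization Strings}

Long-distance synchronization strings~\cite{HS18} also keep non-neighboring intervals far apart in edit distance, provided their total length is at least logarithmic. Finite ones have highly explicit constructions~\cite{HS18,CHLSW}. The infinite one in~\cite[Appendix B]{HS18} has $\eps^{-O(1)}$ symbols and needs $O_\eps(i)$ time for the $i^{th}$ symbol. Section~\ref{sec:long} improves both parameters.

\begin{theorem}\label{thm:long}
For every $0<\eps\le 1/2$ there is an infinite $c$-long-distance $\eps$-synchronization string $S$ with $c=\eps^{-O(1)}$ over an alphabet of size $O(\eps^{-3/2})$. Any substring $S[i,i+m)$ can be computed deterministically in $O_\eps(m+\log i)$ time.
\end{theorem}

\subsection{Application: Twins in Words}

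\emph{Twins} in a word are two equal subsequences occupying disjoint sets of positions. Axenovich, Person, and Puzynina~\cite{APP} asked for the largest number $\LT(k,n)$ such that every word of length $n$ over $k$ letters has twins of that length. They proved $\LT(k,n)=O(k^{-1/2}n)$, and Bukh and Zhou~\cite[Theorem 3]{BZ} proved
\begin{equation}\label{eq:BZ}
\LT(k,n)\ge 3^{-4/3}k^{-2/3}n-3^{-1/3}k^{1/3}.
\end{equation}
Bukh and Zhou also showed that~\eqref{eq:BZ} would be tight up to a constant factor if there were $2k$ permutations of $k$ letters whose pairwise common subsequences have length $O(k^{1/3})$~\cite[Theorem 8]{BZ}. We do not decide whether such permutations exist, but Section~\ref{sec:apps} obtains the conclusion without them.

\begin{theorem}\label{thm:twins}
For all $k\ge1$ and $n\ge 6k$ we have $\LT(k,n)=\Theta(k^{-2/3}n)$.
\end{theorem}

\subsection{Application: Common Subsequences of I.I.D.\ Permutations}

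Bukh and Zhou~\cite[Conjecture 9]{BZ} conjectured that two independent samples from any distribution on the permutations of $n$ letters have an expected longest common subsequence of length at least $\sqrt n$. Houdr\'e and Xu~\cite{HX} proved the lower bound $n^{1/3}$. One ingredient of our construction shows that their bound has the right order, so the conjecture fails for large $n$.

\begin{theorem}\label{thm:iid}
For every $n$ there is a distribution on the permutations of $n$ letters such that independent samples $\pi,\pi'$ satisfy $\mathbb{E}[\LCS(\pi,\pi')]\le 80\,n^{1/3}$.
\end{theorem}

\subsection{Overview of the Construction}

Our starting point is the family of Bukh and Zhou~\cite[Theorem 6]{BZ}, which refines one of Beame, Blais, and Huynh-Ngoc~\cite{BBH}. It consists of $p$ permutations of $\F_p^3$ whose pairwise common subsequences have length $O(p)$. Each permutation lists $p$ parallel planes, and the $p^2$ planes are ordered internally so that any two of them have no common subsequence longer than two.

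We treat the $p^2$ planes as an alphabet, build a synchronization string over it recursively, and replace each plane by a list of its points. Different occurrences of the same plane must then be listed in different orders. To make room for this, we cut each plane into slices of $gp$ points and allow any order inside a slice. This costs a factor $g$ when two different planes are compared. In return, two listings of the same plane can be made to match in only an $O((gp)^{-2/3})$ fraction of their length. Writing $\rho_k$ for the synchronization parameter achieved with $k$ symbols, we get
\[
\rho_{2p^3}\le O(g/p^2)+O\big((gp)^{-2/3}\big)\cdot\rho_{p^2}.
\]
If $\rho_{p^2}\le Kp^{-4/3}$, the right side is $O(g+Kg^{-2/3})\,p^{-2}$. For a large constant $g$, the factor $g^{-2/3}$ absorbs every constant lost in the step, and so the recursion yields $\rho_k=O(k^{-2/3})$.

\section{Definitions and Preliminaries}\label{sec:def}

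\noindent\textbf{Notation.} We write $[n]=\{0,\dots,n-1\}$, number positions from $0$, and identify $\F_p$ with $[p]$. Intervals are nonempty sets of consecutive positions, and $S[I]$ is the substring on the interval $I$. A string is \emph{simple} if no symbol occurs in it twice. Logarithms are binary, and in running times $\log$ and $\log\log$ are taken to be at least $1$. Time is measured on a word RAM with addition, subtraction, multiplication, and integer division. We use Bertrand's postulate in the form that $(x,2x]$ contains a prime for every real $x\ge1$.

\smallskip
\noindent\textbf{Edit distance.} $\LCS(S,S')$ is the length of a longest common subsequence. The insertion-deletion distance is $\ED(S,S')=|S|+|S'|-2\,\LCS(S,S')$.

\begin{definition}[\cite{HS17,HS18}]\label{def:sync}
A string $S$ is an \emph{$\eps$-synchronization string} if all adjacent intervals $I,J$ satisfy $\ED(S[I],S[J])>(1-\eps)(|I|+|J|)$, or equivalently
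\begin{equation}\label{eq:sync}
\LCS(S[I],S[J])<\tfrac{\eps}{2}(|I|+|J|).
\end{equation}
Such a string of length $n$ is \emph{$c$-long-distance} if~\eqref{eq:sync} also holds for all disjoint intervals with $|I|+|J|>c\log n$. An infinite string is $c$-long-distance if all its prefixes are.
\end{definition}

We will work with a variant of the self-matchings of~\cite{HS17} in which a position may be used more than once. This variant behaves well when symbols are replaced by blocks.

A \emph{chain} is a set of pairs of integers, any two of which are comparable in the coordinatewise order. A chain in $I\times J$ has fewer than $|I|+|J|$ elements, because the sum of the coordinates increases along it. A chain is \emph{strict} if no two of its pairs agree in the first coordinate or in the second.

\begin{definition}[Repeat density]
A \emph{repeat} of $S$ is a pair $(t,t')$ with $t<t'$ and $S[t]=S[t']$. For intervals $I,J$, which may overlap, $\mu_S(I,J)$ is the largest size of a chain of repeats in $I\times J$. The \emph{repeat density} of $S$ is
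\[
\rho(S)=\sup_I\frac{\mu_S(I,I)}{|I|}.
\]
\end{definition}

Every string has $\rho(S)\le2$. The next two lemmas show that repeat density and the synchronization parameter agree up to a constant factor.

\begin{lemma}\label{lem:strict}
Suppose every repeat $(t,t')$ of $S$ has $t'-t\ge\Delta$. Then any chain of repeats in $I\times J$ can be made strict by deleting at most $(|I|+|J|)/\Delta$ pairs.
\end{lemma}
\begin{proof}
List the chain in increasing order and delete each pair that agrees in a coordinate with its predecessor in this list. What remains is strict. If $(t,t')$ is followed by $(t,t'')$, then $(t',t'')$ is a repeat, so the second coordinate advances by at least $\Delta$. This happens at most $|J|/\Delta$ times. Likewise the second coordinate stays fixed at most $|I|/\Delta$ times.
\end{proof}

\begin{lemma}\label{lem:equiv}
\textup{(a)} If $\rho(S)<\eps/2$, then $S$ is an $\eps$-synchronization string.

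\textup{(b)} If $S$ is an $\eps$-synchronization string, then every strict chain of repeats in $I\times I$ has at most $\eps|I|$ pairs, and $\rho(S)\le3\eps$.
\end{lemma}
\begin{proof}
(a) A common subsequence of adjacent intervals $I,J$ gives a chain of repeats inside the interval $I\cup J$.

(b) We follow the self-matching argument of~\cite{HS17}. Split the strict chain greedily into consecutive groups: a group that starts with $(t,t')$ takes all following pairs whose first coordinate is less than $t'$. Let $x_1<\dots<x_h$ be the second coordinates of the pairs that start the groups, and let $I=[x_0,x_{h+1})$. The $j^{th}$ group lies in $[x_{j-1},x_j)\times[x_j,x_{j+1})$, so by~\eqref{eq:sync} it has fewer than $\frac\eps2(x_{j+1}-x_{j-1})$ pairs. These bounds sum to at most $\eps|I|$.

For a repeat $(t,t')$, inequality~\eqref{eq:sync} gives $1<\frac\eps2(t'-t+1)\le\eps(t'-t)$. Lemma~\ref{lem:strict} with $\Delta=1/\eps$ now gives $\rho(S)\le3\eps$.
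\end{proof}

\section{Highly Explicit Construction over an Alphabet of Optimal Size}\label{sec:main}

Section~\ref{sec:subst} analyzes a substitution step that we use twice. In Section~\ref{sec:base} it gives a simple infinite string over a polynomially large alphabet. Section~\ref{sec:planes} builds a code from planes in $\F_p^3$. Section~\ref{sec:boost} uses this code in a boosting step that shrinks the alphabet to its optimal size.

\subsection{Substituting Codewords for Symbols}\label{sec:subst}

Replacing symbols by strings with short common subsequences is a familiar device, used for example in~\cite{BZ,HS18,CHLSW}. Our codewords carry two indices, and the two indices come with different guarantees.

\begin{definition}[$(\alpha,\beta)$-code]
A family $\cC=(C_{h,v})_{h\in\Gamma,v\in\Lambda}$ of simple strings of length $\ell$ over $\Sigma$ is an \emph{$(\alpha,\beta)$-code} if
\[
\LCS(C_{h,v},C_{h',v'})\le
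\begin{cases}
\alpha\ell&\text{whenever }h\ne h',\\
\beta\ell&\text{whenever }h=h'\text{ and }v\ne v'.
\end{cases}
\]
For strings $W$ over $\Gamma$ and $V$ over $\Lambda$ of the same finite or infinite length, $\cC[W,V]$ is the string $T$ over $\Sigma\times\{0,1\}$ given by
\[
T[b\ell+x]=\big(C_{W[b],V[b]}[x],\ b\bmod2\big),\qquad x\in[\ell].
\]
We call $[b\ell,(b+1)\ell)$ the $b^{th}$ \emph{block} of $T$.
\end{definition}

\begin{lemma}\label{lem:subst}
Let $\cC$ be an $(\alpha,\beta)$-code and $T=\cC[W,V]$. For intervals $I,J$, let $I',J'$ be the intervals of indices of the blocks that they meet. Then
\begin{equation}\label{eq:subst}
\mu_T(I,J)\le\ell\Big(\alpha(|I'|+|J'|)+\beta\,\mu_W(I',J')+\mu_V(I',J')\Big).
\end{equation}
Moreover, $\rho(T)\le6\alpha+3\beta\rho(W)+3\rho(V)$.
\end{lemma}
\begin{proof}
Take a chain of repeats of $T$ in $I\times J$ and map each repeat to the pair $(b,b')$ of blocks that contain its two positions. The images form a chain in $I'\times J'$. Since codewords are simple, $b<b'$ for each image, and the repeats with image $(b,b')$ form a common subsequence of the two codewords. There are three kinds of images.
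\begin{itemize}
\item $W[b]\ne W[b']$. There are at most $|I'|+|J'|$ of these, each with at most $\alpha\ell$ preimages.
\item $W[b]=W[b']$ and $V[b]\ne V[b']$. These form a chain of repeats of $W$, and each has at most $\beta\ell$ preimages.
\item $W[b]=W[b']$ and $V[b]=V[b']$. These form a chain of repeats of $V$, and each has at most $\ell$ preimages.
\end{itemize}
This proves~\eqref{eq:subst}. If $|I|\le\ell$, then $I$ lies in two consecutive blocks. They have different parities, so $\mu_T(I,I)=0$. If $|I|>\ell$, then $|I'|\le|I|/\ell+2\le3|I|/\ell$, and~\eqref{eq:subst} gives $\mu_T(I,I)\le3|I|\,(2\alpha+\beta\rho(W)+\rho(V))$.
\end{proof}

\subsection{An Infinite String over a Polynomially Large Alphabet}\label{sec:base}

For every integer $q\ge36$ we define an infinite string $V_q$ over $[4q^2]$. Set $V_q[0]=0$, and for $t>0$ set
\begin{equation}\label{eq:V}
V_q[t]=(t\bmod2q)+2q\cdot\Big(V_{q^2}\big[\lfloor t/q\rfloor\big]\bmod\big(q+(t\bmod q)\big)\Big).
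\end{equation}
The recursion terminates because $\lfloor t/q\rfloor<t$. Note that~\eqref{eq:V} holds for $t=0$ as well. In words, each symbol of $V_{q^2}$ is replaced by its residues modulo $q,\dots,2q-1$, much as in a Chinese remainder code~\cite{GRS}.

\begin{lemma}\label{lem:base}
There is an absolute constant $\kappa\ge24$ such that $\rho(V_q)\le\kappa/\sqrt q$ for all $q\ge36$. The substring $V_q[i,i+m)$ can be computed with $O(m+\log\log(i+m))$ operations on integers of $O(\log(q(i+m)))$ bits.
\end{lemma}
\begin{proof}
By the divisor bound~\cite[Theorem 315]{HW}, there is a constant $\kappa_0\ge1$ such that every positive integer $N$ has at most $\kappa_0N^{1/8}$ positive divisors. Put $\kappa=24\kappa_0$. For $v\in[4q^4]$ define a simple string of length $q$ by
\[
C_v[x]=(x,\ v\bmod(q+x)),\qquad x\in[q].
\]
If $v\ne v'$, each symbol shared by $C_v$ and $C_{v'}$ gives a different divisor $q+x$ of $|v-v'|$. Hence $\LCS(C_v,C_{v'})\le\kappa_0(4q^4)^{1/8}\le2\kappa_0\sqrt q$. So these strings form a $(0,2\kappa_0/\sqrt q)$-code $\cC$ in which $\Gamma$ has one element. Up to renaming symbols, \eqref{eq:V} says that $V_q=\cC[W,V_{q^2}]$ for the constant string $W$.

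We prove $\rho(V_q[0,n))\le\kappa/\sqrt q$ by induction on $n$, for all $q$ at once. The case $n=1$ is trivial. For $n\ge2$, the string $V_q[0,n)$ is a prefix of the one obtained by substitution from the first $\lceil n/q\rceil<n$ symbols of $V_{q^2}$. Lemma~\ref{lem:subst}, $\rho(W)\le2$, and $\sqrt q\ge6$ give
\[
\rho(V_q[0,n))\le\frac{12\kappa_0}{\sqrt q}+\frac{3\kappa}{q}\le\frac{\kappa}{\sqrt q}.
\]

To compute $m$ consecutive symbols of $V_q$, we compute at most $m/q+2$ consecutive symbols of $V_{q^2}$ and then spend $O(1)$ operations per output symbol. We stop when only position $0$ is requested. After $j$ steps the positions have been divided by $q^{2^j-1}$. So there are $O(\log\log(i+m))$ steps, and all integers involved are at most $(q(i+m))^{O(1)}$. The requested lengths sum to $O(m+\log\log(i+m))$.
\end{proof}

\subsection{A Code from Planes in $\F_p^3$}\label{sec:planes}

For an odd prime $p$, let $\cP_p$ be the set of the $p^3$ polynomials of degree at most two over $\F_p$. For each $a\in\F_p$, every $P\in\cP_p$ can be written in exactly one way as
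\[
\langle u,y,z\rangle_a:=u+y(X-a)+z(X-a)^2,
\]
and then $u=P(a)$ and $y=P'(a)$. The \emph{plane} $(a,u)$ is the set $\{P\in\cP_p:P(a)=u\}$. Let $g$ be a positive integer. A simple string is \emph{$g$-sorted in the plane $(a,u)$} if all its symbols lie in that plane and $\lfloor P'(a)/g\rfloor$ is non-decreasing along it. Here $P'(a)$ is read as an integer in $[p]$.

The case $g=1$ of the next lemma is the mechanism behind the permutations of Bukh and Zhou~\cite{BZ}.

\begin{lemma}\label{lem:planes}
Two strings that are $g$-sorted in planes $(a,u)\ne(a',u')$ have no common subsequence longer than $2g$.
\end{lemma}
\begin{proof}
If $a=a'$, the planes are disjoint. Otherwise let $P$ lie in both, and write $y(P)=P'(a)$ and $y'(P)=P'(a')$, as integers in $[p]$. The value $y(P)$ determines $P$, since $u'=u+y(P)(a'-a)+z(a'-a)^2$ determines the leading coefficient $z$. Since $P$ has degree at most two,
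\[
y(P)+y'(P)\equiv 2(u-u')(a-a')^{-1}\pmod p.
\]
So the integer $y(P)+y'(P)$ takes at most two values.

Let $P$ precede $Q$ in a common subsequence, and suppose they have the same value of this sum. Sortedness gives $y(Q)>y(P)-g$ and $y'(Q)>y'(P)-g$. The second inequality says that $y(Q)<y(P)+g$. Thus the symbols of the subsequence with a given sum have distinct values of $y$ that pairwise differ by less than $g$. There are at most $g$ of them.
\end{proof}

Next we construct the orders to be used inside a slice. We begin with a standard family. For a prime $s$ and $\sigma\in\F_s$, let $\pi_\sigma$ be the permutation of $[s^2]$ given by
\[
\pi_\sigma[xs+y]=s\cdot\big((x+\sigma y)\bmod s\big)+y,\qquad x,y\in[s].
\]
It consists of $s$ segments, which list the lines of slope $\sigma$ in $\F_s^2$. Lines of different slopes share one point, and the pairs of segments used by a common subsequence form a chain. Therefore
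\begin{equation}\label{eq:lines}
\LCS(\pi_\sigma,\pi_{\sigma'})\le2s\qquad\text{for }\sigma\ne\sigma'.
\end{equation}

Now let $r$ be an odd prime, $j\in\F_r$, and let $F,G$ be simple strings over $\F_r$. Define $E(j,F,G)$ to be the simple string over $\cP_r$ that lists the polynomials $\langle F[x],y,G[z]\rangle_j$ in the lexicographic order of $(x,y,z)\in[|F|]\times[r]\times[|G|]$.

\begin{lemma}\label{lem:E}
We have
\[
\LCS\big(E(j,F,G),E(j',F',G')\big)\le
\begin{cases}
4r&\text{if }j\ne j',\\
r\cdot\LCS(F,F')\cdot\LCS(G,G')&\text{if }j=j'.
\end{cases}
\]
\end{lemma}
\begin{proof}
The string $E(j,F,G)$ consists of at most $r$ segments, which are $1$-sorted in the planes $(j,F[x])$. If $j\ne j'$, a common subsequence uses a chain of fewer than $2r$ pairs of segments. Each pair contributes at most $2$ by Lemma~\ref{lem:planes}.

If $j=j'$, write the symbols of a common subsequence as $\langle u,y,z\rangle_j$. The distinct values of $u$, in order of appearance, form a common subsequence of $F$ and $F'$. For each such $u$ and each of the $r$ values of $y$, the values of $z$ form a common subsequence of $G$ and $G'$.
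\end{proof}

The gain here is that $F$ and $G$ play no role when $j\ne j'$. We can therefore vary them freely to handle the case $j=j'$.

\begin{lemma}\label{lem:average}
Let $d\ge1$ be an integer, let $s,r$ be primes with $s^2<r\le2s^2$, and put $\Omega=\F_r\times\F_s\times\F_s$. There are simple strings $E_{v,w}$ of length $rs^4$ over $\cP_r$, for $v\in[s^d]$ and $w\in\Omega$, such that for all $v\ne v'$,
\[
\frac1{|\Omega|}\sum_{w\in\Omega}\LCS(E_{v,w},E_{v',w})\le\big(8+d(d+2)^2\big)s^2.
\]
Any symbol of $E_{v,w}$ can be computed with $O(d)$ operations.
\end{lemma}
\begin{proof}
Let $\varphi_v$ be the integer polynomial of degree less than $d$ whose coefficients are the base-$s$ digits of $v$. Since $s^2<r$, each $\pi_\sigma$ is a simple string over $\F_r$. For $w=(w_1,w_2,w_3)$ put
\[
E_{v,w}=E\big(\varphi_v(w_1)\bmod r,\ \pi_{\varphi_v(w_2)\bmod s},\ \pi_{\varphi_v(w_3)\bmod s}\big).
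\]
For $v\ne v'$, the polynomials $\varphi_v$ and $\varphi_{v'}$ are distinct both modulo $r$ and modulo $s$. They therefore agree at fewer than $d$ points of each field. Choose $w$ uniformly at random. The first arguments of $E$ coincide with probability at most $d/r$. By~\eqref{eq:lines}, the expected $\LCS$ of the second arguments is at most $2s+(d/s)s^2=(d+2)s$, and the same holds for the third arguments. Since $w_1,w_2,w_3$ are independent, Lemma~\ref{lem:E} bounds the average by
\[
4r+\frac dr\cdot r\cdot(d+2)^2s^2\le\big(8+d(d+2)^2\big)s^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:code}
For every integer $A\ge1$ there is a constant $D\ge1$ with the following property. For every integer $g\ge512$ and every prime $p\ge g^5$, there is an $(\alpha,\beta)$-code over $\cP_p$ with $\Gamma=\F_p^2$, $\Lambda=[p^A]$, length $p^2/1024\le\ell\le p^2$, and
\[
\alpha=\frac{2048\,g}{p^2},\qquad\beta=\frac{64D}{(gp)^{2/3}}.
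\]
Given $p$ and two auxiliary primes smaller than $p$, any symbol of any codeword can be computed with $O(A)$ operations.
\end{theorem}
\begin{proof}
Put $d=6A$ and $D=8+d(d+2)^2$. Choose primes $s$ and $r$ with
\[
\tfrac12(gp/8)^{1/6}<s\le(gp/8)^{1/6},\qquad s^2<r\le2s^2.
\]
Then $r^3\le gp$ and $s^6\ge gp/512\ge p$. In particular $s^d\ge p^A$, so Lemma~\ref{lem:average} supplies strings $E_{v,w}$ for all $v\in\Lambda$. Since $p\ge g^5$, the number $|\Omega|=rs^2$ satisfies
\[
\frac{(gp)^{2/3}}{64}\le s^4\le|\Omega|\le2s^4\le\frac{(gp)^{2/3}}2\le\frac pg.
\]
Let $L$ be the largest multiple of $|\Omega|$ that is at most $p/g$, so that $L\ge p/(2g)$. For $\lambda\in[L]$, let $w(\lambda)$ be the element of $\Omega$ with number $\lambda\bmod|\Omega|$ in lexicographic order. Every element of $\Omega$ occurs equally often as $w(\lambda)$.

Identify $\cP_r$ with $[r^3]\subseteq[gp]$. For a plane $h=(a,u)$ and $\lambda\in[L]$, define the injection
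\[
\iota_{h,\lambda}(x)=\big\langle u,\ \lambda g+\lfloor x/p\rfloor,\ x\bmod p\big\rangle_a,\qquad x\in[r^3].
\]
Its image lies in the $\lambda^{th}$ \emph{slice} of the plane, namely the set of its points with $\lfloor P'(a)/g\rfloor=\lambda$. Applying these maps symbol by symbol, define $C_{h,v}$ as the concatenation
\[
C_{h,v}=\iota_{h,0}(E_{v,w(0)})\cdot\iota_{h,1}(E_{v,w(1)})\cdots\iota_{h,L-1}(E_{v,w(L-1)}).
\]
This string is simple and $g$-sorted in the plane $h$. Its length $\ell=Lrs^4$ is at most $p^2$ and at least $\frac p{2g}\cdot\frac{gp}{512}=p^2/1024$.

If $h\ne h'$, Lemma~\ref{lem:planes} gives $\LCS(C_{h,v},C_{h',v'})\le2g\le\alpha\ell$. If $h=h'$ and $v\ne v'$, symbols can be matched only within a slice. Lemma~\ref{lem:average} then gives
\[
\LCS(C_{h,v},C_{h,v'})\le\sum_{\lambda\in[L]}\LCS(E_{v,w(\lambda)},E_{v',w(\lambda)})\le LDs^2=\frac{D}{rs^2}\,\ell\le\beta\ell.
\]
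The bound on the number of operations is immediate from the formulas.
\end{proof}

\subsection{Boosting: From Polynomial to Optimal Alphabet Size}\label{sec:boost}

We now show that any construction over polynomially large alphabets can be turned into one over alphabets of optimal size.

\begin{theorem}\label{thm:boost}
Let $A\ge1$ be an integer and $K_0\ge1$. Suppose that for every prime $p\ge5$ we are given an infinite string $U_p$ over $[p^A]$ with $\rho(U_p)\le K_0p^{-2}$. Then there is a constant $K=K(A,K_0)$ and, for every integer $k\ge1$, an infinite string $S_k$ over $[k]$ with $\rho(S_k)\le Kk^{-2/3}$.
\end{theorem}
\begin{proof}
Take $D$ from Theorem~\ref{thm:code} and put
\[
g=\lceil(2688D)^{3/2}\rceil,\qquad k_0=16g^{15},\qquad K=\max\big\{2k_0^{2/3},\ 14(12288g+3K_0)\big\}.
\]
We use induction on $k$. For $k<k_0$, let $S_k$ be a constant string. Then $\rho(S_k)\le2\le Kk^{-2/3}$.

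For $k\ge k_0$, choose a prime $p$ with $2p^3\le k<16p^3$. Then $p\ge g^5$, $p^2<k$, and $p^{-2}\le7k^{-2/3}$. Let $\cC$ be the code of Theorem~\ref{thm:code}. Identify $[p^2]$ with $\F_p^2$ and define
\begin{equation}\label{eq:S}
S_k=\cC[S_{p^2},U_p].
\end{equation}
This string uses at most $2p^3\le k$ symbols, which we number by elements of $[k]$. By Lemma~\ref{lem:subst} and the induction hypothesis, $\rho(S_k)$ is at most
\begin{align}
6\alpha+3\beta Kp^{-4/3}+3K_0p^{-2}
&=p^{-2}\big(12288g+3K_0+192Dg^{-2/3}K\big)\nonumber\\
&\le7k^{-2/3}\Big(\frac K{14}+\frac K{14}\Big)=Kk^{-2/3}.\label{eq:rec}
\end{align}
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:boost} with $U_p=V_{p^4}$. This string has at most $4p^8\le p^9$ symbols, and $\rho(U_p)\le\kappa p^{-2}$ by Lemma~\ref{lem:base}. So we may take $A=9$ and $K_0=\kappa$, and $K$ is an absolute constant. For $k=\lceil(3K/\eps)^{3/2}\rceil$ we get $\rho(S_k)\le\eps/3$. By Lemma~\ref{lem:equiv}(a), $S_k$ is an $\eps$-synchronization string.

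Since $p^2\le k^{2/3}$, the recursion~\eqref{eq:S} has $O(\log\log k)$ levels. Each level needs three primes, all at most $k^{1/3}=O(\eps^{-1/2})$. We take the largest admissible ones and find them with a sieve in $O(1/\eps)$ time. To produce $m'$ consecutive symbols at one level, we request at most $m'/\ell+2$ consecutive symbols from each of $S_{p^2}$ and $U_p$, and then spend $O(1)$ operations per output symbol. Since $\ell\ge2$, the requested lengths sum to $O(m+\log\log k)$ over all levels. By Lemma~\ref{lem:base}, each level adds $O(\log\log(i+m))$ further operations. All integers involved are at most $(k(i+m))^{O(1)}$.
\end{proof}

\section{Infinite Long-Distance Synchronization Strings}\label{sec:long}

We run the boosting step again, with strings $U_p$ that also control distant intervals. The following property passes through substitution.

\begin{definition}
An infinite string $S$ is \emph{$(\eta,c)$-separated} if $\rho(S)\le\eta$ and
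\[
\mu_S(I,J)\le\eta(|I|+|J|)+c\log n
\]
for all $n\ge2$ and all intervals $I,J\subseteq[n]$.
\end{definition}

We use the finite construction of Haeupler and Shahrasbi as a black box.

\begin{theorem}[{\cite[Theorem 4.15]{HS18}}]\label{thm:HS}
For every $0<\eta\le1/2$ and every $N$, there is a $c_0$-long-distance $\eta$-synchronization string of length $N$ with $c_0=\eta^{-O(1)}$ over an alphabet of size $\eta^{-O(1)}$. Any $\log N$ consecutive symbols of it can be computed deterministically in $O_\eta(\log N)$ time.
\end{theorem}

As in~\cite{HS18}, we obtain an infinite string from finite pieces of growing length. To keep different pieces apart, we add a track that oscillates at a different frequency on each piece. Strings of this kind were used by Bukh and Ma~\cite{BM} and by Bukh, Guruswami, and H{\aa}stad~\cite{BGH}.

\begin{lemma}\label{lem:guide}
For every $0<\eta\le1/2$ there is a $(7\eta,\eta^{-O(1)})$-separated infinite string $U$ over an alphabet of size $\eta^{-O(1)}$. Any substring $U[i,i+m)$ can be computed in $O_\eta(m+\log i)$ time.
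\end{lemma}
\begin{proof}
Let $R$ be the least power of two with $R\ge1/\eta$. For $e\ge0$, the $e^{th}$ \emph{epoch} is the interval of positions $t$ with $2^{R^e}\le t+2<2^{R^{e+1}}$. Let $Z_e$ be the string of length $2^{R^{e+1}}$ from Theorem~\ref{thm:HS}. Let $V=V_q$ with $q=\lceil(\kappa/\eta)^2\rceil$, so that $\rho(V)\le\eta$. For $t$ in epoch $e$, put
\[
U[t]=\big(Z_e[t],\ \lfloor t/R^e\rfloor\bmod R,\ V[t]\big).
\]
The alphabet has size $\eta^{-O(1)}$, and $\rho(U)\le\rho(V)\le\eta$. The time bound follows from Theorem~\ref{thm:HS} and Lemma~\ref{lem:base}, because the numbers $\log|Z_e|=R^{e+1}$ over the epochs meeting $[i,i+m)$ sum to $O(R\log(i+m))$.

Fix $n\ge2$ and let $e^*$ be the epoch of position $n-1$. Then $R^{e^*}\le\log(n+1)\le2\log n$.

\smallskip
\emph{Strict chains between disjoint intervals.} Let $I,J\subseteq[n]$ with $\max I<\min J$, and take a strict chain of repeats in $I\times J$. Split it into pieces according to the epochs $e\le f$ of the two coordinates. Let $I_{ef}$ and $J_{ef}$ be the smallest intervals containing the first and the second coordinates of a nonempty piece. The pieces are consecutive parts of a strict chain, so the $I_{ef}$ are pairwise disjoint, and so are the $J_{ef}$.

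A piece with $e=f$ gives a common subsequence of $Z_e[I_{ee}]$ and $Z_e[J_{ee}]$. By the long-distance property, it has at most $\eta(|I_{ee}|+|J_{ee}|)+c_0R^{e+1}$ pairs.

For $e<f$ we use the second track. The interval $J_{ef}$ splits into at most $|J_{ef}|/R^f+2$ runs on which this track is constant. Different runs are matched into disjoint subintervals of $I_{ef}$. A subinterval of length $y$ contains at most $y/R+R^e$ copies of any one symbol of the track. So the piece has at most
\[
\frac{|I_{ef}|}R+\Big(\frac{|J_{ef}|}{R^f}+2\Big)R^e\le\eta(|I_{ef}|+|J_{ef}|)+2R^e
\]
pairs. Since $R\ge2$, the additive terms of all pieces sum to at most
\[
\sum_{e\le e^*}\big(c_0R^{e+1}+2(e^*-e)R^e\big)\le(2c_0R+4)R^{e^*}\le c_1\log n,\qquad c_1=4c_0R+8.
\]
Thus the strict chain has at most $\eta(|I|+|J|)+c_1\log n$ pairs.

\smallskip
\emph{All chains between disjoint intervals.} Since $\rho(U)\le\eta$, each repeat $(t,t')$ has $t'-t+1\ge1/\eta$, and hence $t'-t\ge1/(2\eta)$. Lemma~\ref{lem:strict} now gives
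\begin{equation}\label{eq:disjoint}
\mu_U(I,J)\le3\eta(|I|+|J|)+c_1\log n\qquad\text{whenever }\max I<\min J.
\end{equation}

\smallskip
\emph{Arbitrary intervals.} A repeat $(t,t')\in I\times J$ satisfies $t<\min J$, or $t'>\max I$, or $t,t'\in I\cap J$. We bound the first two kinds by~\eqref{eq:disjoint}, applied to suitable subintervals, and the third by $\rho(U)\le\eta$. This gives $\mu_U(I,J)\le7\eta(|I|+|J|)+2c_1\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Let $U_p$ be the string of Lemma~\ref{lem:guide} with $\eta=p^{-2}$. For some absolute constant $A$, it has at most $p^A$ symbols and is $(7p^{-2},p^A)$-separated. Construct the strings $S_k$ as in Theorem~\ref{thm:boost} with $K_0=7$. We claim that $S_k$ is $(Kk^{-2/3},k^B)$-separated for an absolute constant $B$.

The bound on $\rho(S_k)$ is Theorem~\ref{thm:boost}. For $k<k_0$ the other bound is trivial, since $Kk^{-2/3}\ge2$. For $k\ge k_0$, let $I,J\subseteq[n]$ and insert the bounds for $S_{p^2}$ and $U_p$ into~\eqref{eq:subst}. Using $|I'|+|J'|\le(|I|+|J|)/\ell+4$ and $\beta\le1$, we get
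\[
\mu_{S_k}(I,J)\le\big(\alpha+\beta Kp^{-4/3}+7p^{-2}\big)(|I|+|J|+4\ell)+\ell\,(p^{2B}+p^A)\log n.
\]
By~\eqref{eq:rec}, the first factor is at most $Kk^{-2/3}$. Since $\ell\le p^2\le k^{2/3}$ and $\log n\ge1$, it follows that
\[
\mu_{S_k}(I,J)\le Kk^{-2/3}(|I|+|J|)+\big(4K+k^{2/3}(k^{2B/3}+k^{A/3})\big)\log n.
\]
If $B$ is large enough in terms of $K$ and $A$, the coefficient of $\log n$ is at most $k^B$ for all $k\ge2$. The claim follows by induction.

Now take $k=\lceil(5K/\eps)^{3/2}\rceil$ and $c=5k^B/\eps=\eps^{-O(1)}$. By Lemma~\ref{lem:equiv}(a), $S_k$ is an $\eps$-synchronization string. If $I,J\subseteq[n]$ are disjoint, $I$ is to the left of $J$, and $l=|I|+|J|>c\log n$, then
\[
\LCS(S_k[I],S_k[J])\le\mu_{S_k}(I,J)\le\frac{\eps l}5+\frac{\eps l}5<\frac{\eps l}2.
\]
So every prefix is $c$-long-distance. The running time is bounded as in the proof of Theorem~\ref{thm:main}, with Lemma~\ref{lem:guide} in place of Lemma~\ref{lem:base}.
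\end{proof}

Theorem~\ref{thm:long} does not depend on our use of unit-cost multiplication. By Lemma~\ref{lem:equiv}(b), the string $V$ in Lemma~\ref{lem:guide} may be replaced by the infinite $(\eta/3)$-synchronization string of~\cite{HS18}. Apart from calls to the algorithms of~\cite{HS18}, positions are then only added, compared, shifted, and divided by constants that depend on $\eps$.

\section{Applications: Twins in Words and I.I.D.\ Permutations}\label{sec:apps}

\subsection{Twins in Words}

\begin{proof}[Proof of Theorem~\ref{thm:twins}]
For $n\ge6k$, the second term of~\eqref{eq:BZ} is at most half of the first, which gives the lower bound. For the upper bound, take the first $n$ symbols of the string $S_k$ from the proof of Theorem~\ref{thm:main}. Suppose they contain twins at positions $t_1<\dots<t_m$ and $t'_1<\dots<t'_m$. The $m$ pairs $(\min\{t_j,t'_j\},\max\{t_j,t'_j\})$ form a chain of repeats. Hence $m\le\rho(S_k)\,n\le Kk^{-2/3}n$.
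\end{proof}

\subsection{Common Subsequences of I.I.D.\ Permutations}

\begin{proof}[Proof of Theorem~\ref{thm:iid}]
The claim is trivial for $n<8$. Otherwise choose primes $r\in(n^{1/3},2n^{1/3}]$ and $s\in(\sqrt r,2\sqrt r]$, and note that $r$ is odd. For $\sigma\in\F_s$, let $F_\sigma$ be the permutation of $\F_r$ obtained from $\pi_\sigma$ by deleting all symbols outside $[r]$. By~\eqref{eq:lines}, independent uniform $\sigma,\sigma'$ satisfy
\[
\mathbb{E}[\LCS(F_\sigma,F_{\sigma'})]\le2s+\frac1s\cdot s^2\le6\sqrt r.
\]
Choose $j\in\F_r$ and $\sigma,\tau\in\F_s$ independently and uniformly. Then $E(j,F_\sigma,F_\tau)$ is a random permutation of $\cP_r$. By Lemma~\ref{lem:E}, two independent copies of it have expected $\LCS$ at most
\[
4r+\frac1r\cdot r\cdot(6\sqrt r)^2=40r\le80\,n^{1/3}.
\]
Restricting the permutations to a fixed set of $n\le r^3$ symbols cannot increase the $\LCS$.
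\end{proof}

\appendix

\section{Alphabet Size vs String Length}\label{app:lower}

The lower bound in Theorem~\ref{thm:tight} is not new. It is the bound of~\cite{CHLSW}, and the argument below is that of~\cite[Theorem 3]{BZ}. It rests on a lemma of Beame and Huynh-Ngoc~\cite[Lemma 5.9]{BH}: among any three permutations of $k$ objects, some two have a common subsequence of length at least $k^{1/3}$.

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
For the upper bound, use either $n$ distinct symbols or a prefix of the string in Theorem~\ref{thm:main}.

For the lower bound, let $S$ be an $\eps$-synchronization string of length $n$ over $k$ symbols. If $k>n/5$ we are done, so assume $n\ge5k$. Among the first $5k$ positions, group the occurrences of each symbol into disjoint triples $t_1<t_2<t_3$. At most $2k$ positions are left over, so we can select $k$ triples. Sorting them by $t_1$, by $t_2$, and by $t_3$ gives three permutations of $k$ objects. Two of these, say those for $t_a$ and $t_b$ with $a<b$, have a common subsequence of length at least $k^{1/3}$. The pairs $(t_a,t_b)$ of the triples in this subsequence form a strict chain of repeats. Lemma~\ref{lem:equiv}(b) gives $k^{1/3}\le5\eps k$, that is, $k\ge(5\eps)^{-3/2}$.
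\end{proof}

\end{document}
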